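\documentclass[oneside,a4paper]{article}
\usepackage{amsmath,amssymb}

\newcounter{thm}[section]
\renewcommand{\thethm}{\thesection.\arabic{thm}}
\newenvironment{thm}[1]{\par\medskip\noindent\refstepcounter{thm}{\bfseries\thethm. #1.}\ \itshape}{\par\medskip}
\newcommand{\parbf}[1]{\par\medskip\noindent{\bfseries #1}}
\newcommand{\parit}[1]{\par\medskip\noindent{\itshape #1}}
\newcommand{\qeds}{\hfill$\square$\par\medskip}
\def\HH{\mathbb H}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\QQ{\mathbb Q}
\def\CC{\mathbb C}
\def\CP{\mathbb{C}\mathrm{P}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cen}{Cen}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{Symplectic Fano manifolds\\ with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is about the topology of the following class of manifolds.

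\begin{thm}{Definition}
A closed connected symplectic manifold $(Y,\omega)$ is called a \emph{symplectic Fano manifold} if $c_1(Y)=[\omega]$ in $H^2(Y,\RR)$.
\end{thm}

Such manifolds are also called \emph{monotone}.
The basic examples are complex Fano manifolds.
These are simply connected, and in each dimension they form finitely many deformation families; see \cite{KMM}.
Our main result says that in the symplectic category the Fano condition puts no restriction on the fundamental group, and that fixing the group does not restore finiteness.

\begin{thm}{Theorem}\label{thm:fano}
Every finitely presented group $G$ is the fundamental group of a smooth symplectic Fano manifold $Y$ of real dimension $36$.

Moreover, for given $G$ the second Betti number of $Y$ can be made arbitrarily large.
\end{thm}

Products with projective spaces give the same statement in all even dimensions above $36$.
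The case of the trivial group is already of interest.

\begin{thm}{Corollary}\label{cor}
Simply connected symplectic Fano manifolds of dimension $36$ have infinitely many homotopy types.
Only finitely many of these types contain a complex Fano manifold.
\end{thm}

Theorem~\ref{thm:fano} is derived from two results on discrete groups.
For a group $\Gamma$ of isometries of a symmetric space, denote by $\Tor\Gamma$ the set of its elements of finite order.
Denote by $\Cen\Gamma$ the set of its \emph{central symmetries};
that is, the elements which fix a point and act as $-1$ on the tangent space there.

In Section~\ref{sec:polytope} we describe a compact Coxeter polytope in $\HH^6$ with $13$ facets and an action of the symmetric group $S_3$.
Let $\Gamma_{\!13}$ be the group generated by this $S_3$ and the reflections in the facets.

\begin{thm}{Theorem}\label{thm:central}
For every finitely presented group $G$ there is an orientation preserving subgroup $\Gamma$ of finite index in $\Gamma_{\!13}$ such that
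\[\<\Cen\Gamma\>=\<\Tor\Gamma\>\quad\text{and}\quad\Gamma/\<\Cen\Gamma\>\cong G.\]
Moreover, $\Gamma$ can be chosen so that some product of an odd number of elements of $\Cen\Gamma$ is the identity.
\end{thm}

By Armstrong's theorem \cite{armstrong}, $\pi_1(\HH^6/\Gamma)=\Gamma/\<\Tor\Gamma\>$.
So the action of $\Gamma_{\!13}$ is \emph{telescopic} in the sense of Panov and Petrunin \cite{PP}.
The essential point for us is that the central symmetries alone produce all the relations of $G$.

The quotient $\HH^6/\Gamma$ has a complicated singular set.
After adding two more factors, the singular set can be made as simple as possible.

\begin{thm}{Theorem}\label{thm:sparse}
For every finitely presented group $G$ and every $\rho>0$ there is a cocompact lattice $\Delta\subset(\Isom^+\HH^6)^3$ with the following properties.
\begin{enumerate}
\item The fundamental group of $(\HH^6)^3/\Delta$ is isomorphic to $G$.
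\item Every nontrivial element of $\Tor\Delta$ is a central symmetry of $(\HH^6)^3$.
\item The distance between any two centers of these symmetries is more than $\rho$.
\item The centers form more than $\rho$ orbits of $\Delta$.
\end{enumerate}
\end{thm}

\parbf{Remarks.}
Every finitely presented group is the fundamental group of a compact complex threefold (Taubes \cite{T}), of a closed symplectic $4$-manifold (Gompf \cite{gompf}), and of a closed symplectic $6$-manifold with $c_1=0$ (Fine and Panov \cite{FP1}, using \cite{PP}).
Positivity of $c_1$ is a much more rigid condition.
In dimension $4$ it forces the manifold to be diffeomorphic to a del Pezzo surface \cite{OO}.
In dimension $6$, together with a Hamiltonian circle action, it forces simple connectedness \cite{LP}.

Non-algebraic symplectic Fano manifolds go back to Reznikov \cite{reznikov}; see also Fine and Panov \cite{FP}.
They are the twistor spaces of hyperbolic manifolds of even dimension at least $6$.
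As far as we know, all earlier non-algebraic examples fiber over aspherical manifolds; in particular, none is simply connected.

The scheme of our proof is to take a twistor space over a hyperbolic orbifold and resolve its singularities.
This scheme, and the idea of obtaining all groups by killing the torsion in subgroups of one lattice, are taken from \cite{FP,FP1,PP}.
Compact Coxeter polytopes in $\HH^6$ defined over $\ZZ[\sqrt2]$ were first found by Bugaenko \cite{bugaenko}, and Allcock \cite{allcock} used facets with even labels to produce many subgroups from them.
Quotients of fiber products by their torsion, which appear in Section~\ref{sec:sparse}, are familiar from the study of product-quotient surfaces \cite{BCGP}.

\parbf{Outline of the proof.}
Three of the thirteen facets of our polytope have only even labels.
In Section~\ref{sec:polytope} we show that the pattern formed by their translates is governed by the root lattice $E_6$.

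In Section~\ref{sec:central} we draw an arbitrary graph in this lattice.
This gives a finite index subgroup of $\Gamma_{\!13}$ which maps onto a prescribed right-angled Coxeter group, with kernel generated by central symmetries.
Theorem~\ref{thm:central} follows.

In Section~\ref{sec:sparse} we couple $\Gamma$, through a finite quotient, with an irreducible lattice acting on $\HH^6\times\HH^6$.
The new factors move the centers apart.
By Margulis' normal subgroup theorem, they can be arranged to add nothing to the fundamental group.

In Section~\ref{sec:fano} we blow up the singularities of the twistor space.
The Fano condition dictates the size of each blow-up, and the distance between the centers provides the room for it.

\section{Motivation}

At the end of \cite{PP}, Panov and Petrunin point out that a telescopic action on $\HH^6$ would give symplectic Fano \emph{orbifolds} with arbitrary fundamental group.
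Their other applications concern smooth manifolds, so one is led to the following.

\begin{thm}{Question}
Which groups are fundamental groups of smooth symplectic Fano manifolds?
\end{thm}

Let us explain why a telescopic action is not enough to answer it.
This discussion is not used in the proofs.

\parit{Rotations.}
The twistor space of $\HH^6$ has fiber $\CP^3$, and $c_1$ takes the value $2$ on a line in a fiber.
Consider the half-turn around a subspace of codimension $2$.
In each fiber over the subspace it fixes two skew lines, and along them the quotient has singularities of type $\CC^3/\pm1$.
Blow these up.
A line joining the two fixed lines becomes a symplectic sphere with $c_1=1-\tfrac12-\tfrac12=0$, so the result is not Fano.
A central symmetry does not cause this problem, since it acts trivially on the fiber over its center.
This is the reason for Theorem~\ref{thm:central}.

\parit{Sizes.}
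A crepant resolution keeps the equation $c_1=0$ however small the exceptional set is.
The equation $c_1=[\omega]$ is different: it requires an exceptional set of a definite size.
On the other hand, in a hyperbolic orbifold one expects that killing very distant centers is a small cancellation quotient, which leaves the group large.
Theorem~\ref{thm:sparse} avoids this conflict by passing to higher rank.

\section{A Coxeter polytope}\label{sec:polytope}

We use standard facts on reflection groups, for which we refer to \cite{vinberg}.
In this section $\{i,j,k\}=\{0,1,2\}$,
\[\alpha=1+\sqrt2\quad\text{and}\quad\kappa=2+\sqrt2 .\]

Write $\RR^{6,1}$ as an orthogonal sum $E_0\oplus E_1\oplus E_2\oplus\RR t$, where $t\cdot t=-\sqrt2$ and $E_i$ are Euclidean planes.
In $E_i$ choose a basis $x_i,m_i$ such that
\[x_i\cdot x_i=2,\qquad m_i\cdot m_i=2\kappa,\qquad x_i\cdot m_i=-\kappa .\]
Define $\xi_i,\eta_i\in E_i$ by $\xi_i\cdot x_i=\eta_i\cdot m_i=-1$ and $\xi_i\cdot m_i=\eta_i\cdot x_i=0$.
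Then $\xi_i\cdot\xi_i=\kappa$, $\xi_i\cdot\eta_i=\kappa/2$ and $\eta_i\cdot\eta_i=1$.
Set
\[o=\xi_0+\xi_1+\xi_2+\alpha t,\qquad y_i=\xi_i+t,\qquad w_i=\xi_i+2\alpha(\eta_j+\eta_k)+\alpha^2t .\]
These seven vectors have square $2$.
The table lists all nonzero products of distinct vectors among $o,x_i,y_i,w_i,m_i$, and the position of the corresponding hyperplanes.
\[
\begin{array}{c|c|c}
\text{pairs}&\text{product}&\text{hyperplanes}\\ \hline
(o,x_i),\ (x_i,y_i),\ (x_i,w_i)&-1&\text{angle }\pi/3\\
(y_i,y_j)&-\sqrt2&\text{angle }\pi/4\\
(x_i,m_i)&-\kappa&\text{angle }\pi/8\\
(w_i,y_i),\ (w_i,m_j)&-2\alpha&\text{ultraparallel}\\
(w_i,w_j)&-\sqrt2\,\alpha^2&\text{ultraparallel}
\end{array}
\]
Let $P$ be the set of points $p$ such that $p\cdot r\le0$ for each of these thirteen vectors $r$.

\begin{thm}{Lemma}
$P$ is a compact Coxeter polytope in $\HH^6$ with $13$ facets.
\end{thm}

\parit{Proof.}
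Use the affine chart $p=v_0+v_1+v_2+t/\sqrt2$ with $v_i\in E_i$.
In this chart $\HH^6$ is the ball $\sum|v_i|^2<1/\sqrt2=0.707\ldots$
Set $a_i=v_i\cdot\xi_i$ and $b_i=v_i\cdot\eta_i$, so that
\[p\cdot y_i=a_i-1,\qquad p\cdot o=a_0+a_1+a_2-\alpha,\qquad p\cdot w_i=a_i+2\alpha(b_j+b_k)-\alpha^2 .\]

The inequalities for $x_i,m_i,y_i$ define a triangle in $E_i$.
Its vertices are $0$, the \emph{short} vertex $\xi_i/\kappa$, and the \emph{long} vertex $2\eta_i/\kappa$.
At the last two, the triple $(a_i,b_i,|v_i|^2)$ equals $(1,\tfrac12,0.292\ldots)$ and $(1,\tfrac2\kappa,0.343\ldots)$ respectively.

Cut the product of the three triangles by the inequality for $o$.
We get a simple polytope $P'$ with vertices of two kinds.
At a vertex of the first kind, each $v_i$ is a vertex of its triangle, and at least one of them is $0$.
At a vertex of the second kind, $v_j$ and $v_k$ are nonzero vertices, and $v_i$ is $\sqrt2-1$ times a nonzero vertex.
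Call a vertex of the second kind \emph{$i$-bad} if both $v_j$ and $v_k$ are long.

At a vertex which is not bad, $\sum|v_i|^2<0.7$.
Further, $p\cdot w_i$ is positive at the two $i$-bad vertices and negative at all the others, while $p\cdot(w_i+w_j)<0$ at all vertices.
Thus $P$ is obtained from $P'$ by three disjoint truncations.
The $i$-th of them removes the edge joining the $i$-bad vertices; this edge lies in the five facets $o,x_j,y_j,y_k,x_k$.

Each new vertex lies in $w_i$, in one of $x_i,m_i$, and in four of these five facets.
Its Coxeter diagram is therefore one of
\[F_4A_1^2,\quad B_4A_1^2,\quad A_4A_1^2,\quad F_4A_2,\quad B_6,\quad E_6 .\]
All of them are positive definite, so the new vertices lie in $\HH^6$.
\qeds

We will use the same letter for a vector, its facet and its reflection.
The group $S_3$ acts by permuting the indices; let $\sigma$ be the transposition of $1$ and $2$.
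The group $\Gamma_{\!13}$ is the semidirect product of the Coxeter group of $P$ and $S_3$.

\parbf{Four central symmetries.}
The reflections $o,x_1,y_1,y_2$ generate the group $B_4$ of signed permutations.
Its sign changes are
\[\varepsilon_1=y_2,\qquad \varepsilon_2=y_1\varepsilon_1y_1,\qquad \varepsilon_3=x_1\varepsilon_2x_1,\qquad \varepsilon_4=o\,\varepsilon_3\,o .\]
Set $u=\varepsilon_1\varepsilon_2=(y_1y_2)^2$.
A product of two different sign changes is conjugate to $u$ in $B_4$.
The elements
\[\tau_1=m_0\,m_2\,\varepsilon_1\varepsilon_2\varepsilon_3\varepsilon_4
\qquad\text{and}\qquad
\tau_2=(x_0m_0)^4\,m_1\,m_2\,\varepsilon_1\varepsilon_2\]
are the central symmetries at vertices of $P$ of types $B_4A_1^2$ and $I_2(8)B_2A_1^2$.

Each of the sets $\{x_1,x_2,o,x_0,y_0\}$ and $\{x_1,x_2,o,x_0,w_0\}$ generates a group of type $D_5$.
Let $\tau_3$ and $\tau_4$ be the products of $\sigma$ with the longest elements of these two groups.
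Such a product acts as $-1$ on the span of the five vectors.
The $(-1)$-eigenspace of $\sigma$ is a plane which meets this span in a line, so on the orthogonal complement of the span the product is a reflection.
Hence $\tau_3$ and $\tau_4$ are central symmetries as well.

\parbf{Walls.}
Let $U\subset\Gamma_{\!13}$ be generated by $S_3$ and all the reflections except $m_0,m_1,m_2$.
The union $UP$ is a Coxeter polyhedron with infinitely many facets $gm_i$, $g\in U$.
We call them \emph{walls}.
We have $\Gamma_{\!13}=M\rtimes U$, where $M$ is the Coxeter group generated by the reflections in the walls.

There are two kinds of intersecting pairs of walls.
The walls $gm_i$ and $gx_im_i$ meet at angle $\pi/4$.
The walls $gm_i$ and $gm_j$ meet at a right angle; only these will be called \emph{adjacent}.

\parbf{The lattice $E_6$.}
Let $K$ be the normal closure of $u$ in $U$, and set $\Pi=U/K$.
In $\Pi$ the generators $y_i$ commute.
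So the seven generators $o,x_i,y_i$ form the affine diagram $\tilde E_6$, and they still do if $y_0$ is replaced by $w_0$.
The presentation of $\Pi$ shows that $\Pi=A*_CB$, where
\[C=\<o,x_0,x_1,x_2,y_1,y_2,\sigma\>,\qquad A=\<C,y_0,S_3\>,\qquad B=\<C,w_0\> .\]
Here $C=W(E_6)\times\{\pm1\}$ is the automorphism group of the root lattice $Q$ of type $E_6$.
Further, $A=Q^*\rtimes C$ and $B=Q\rtimes C$, where $Q^*$ is the dual lattice.
Thus
\[\Pi=(Q^*\ast Q)\rtimes C .\]
We call the projection $U\to C$ the \emph{linear part}.
Denote the translations in $A$ by $t^*_q$ and those in $B$ by $t_q$.
Set $\iota=-1\in C$ and
\[\Pi_1=(Q^*\ast Q)\rtimes\<\iota\>=(Q^*\rtimes\<\iota\>)\ast_{\<\iota\>}(Q\rtimes\<\iota\>).\]

Recall that the minimal vectors of $Q^*$ have square $\tfrac43$ and form one $C$-orbit.
The vectors of square $4$ in $Q$ also form one orbit, and they represent $27$ nonzero classes of $Q/2Q$; see \cite[Chapter 4]{CS}.

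\begin{thm}{Lemma}\label{lem:lift}
The following elements of $\Pi$ are images of central symmetries in $U$:
\begin{enumerate}
\item $t^*_q\iota$, if $q$ is congruent modulo $2Q^*$ to a minimal vector of $Q^*$;
\item $t_q\iota$, if $q$ is congruent modulo $2Q$ to a vector of square $4$.
\end{enumerate}
\end{thm}

\parit{Proof.}
The special vertices of the Euclidean simplex $\tilde E_6$ are $0$ and two minimal vectors $\varpi,\varpi'\in Q^*$ with $\varpi\cdot\varpi'=\tfrac23$.
The group $D_5$ fixes the edge $[\varpi,\varpi']$ and $\sigma$ reverses it.
So the images of $\tau_3$ and $\tau_4$ are $t^*_q\iota$ and $t_q\iota$ for $q=\varpi+\varpi'$.
This vector has square $4$, and modulo $2Q^*$ it is congruent to the minimal vector $\varpi-\varpi'$.
It remains to conjugate by $A$ and by $B$.
\qeds

\parbf{Colors.}
By a \emph{color} we mean one of the $36$ pairs $\pm r$ of roots of $E_6$.
The linear part of $gy_ig^{-1}$ is the reflection in a root; this root defines the color of the wall $gm_i$.
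Adjacent walls have orthogonal colors.
Walls meeting at angle $\pi/4$ have distinct nonorthogonal colors.

Let us list the walls modulo $K$.
For the root $\theta$ which extends $E_6$ to $\tilde E_6$, taken with the appropriate sign, we have $y_0=t^*_\theta s_\theta$ and $w_0=t_\theta s_\theta$ in $\Pi$; here $s_\theta$ is the reflection in $\theta$.
The stabilizer of the wall $m_0$ in $U$ is generated by $o,x_1,x_2,y_1,y_2,\sigma,y_0,w_0$.
The first six of these generate the stabilizer $C_\theta$ of $\theta$ in $C$, which contains $\iota s_\theta$.
So the stabilizer of $m_0$ has image
\[C_\theta\times\<t^*_\theta\iota,\ t_\theta\iota\>\subset\Pi .\]
(In particular, the color is well defined.)

For $g\in\Pi_1$ and a root $r$, set $[g,r]=gc\,m_0$, where $c\in C$ and $c\theta=r$.
This is a $K$-orbit of walls of color $\pm r$.
Every $K$-orbit has this form, and all coincidences are consequences of
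\begin{equation}\label{eq:walls}
[g,r]=[g\iota,-r]=[gt_r,-r]=[gt^*_r,-r].
\end{equation}

\begin{thm}{Lemma}\label{lem:adjacent}
Modulo $K$, any pair of adjacent walls has the form $[g,r]$, $[gt^*_q,s]$ with $r\perp s$.
Conversely, for any $g\in\Pi_1$ and any roots $r\perp s$ there is $q\in Q^*$ such that $[g,r]$ and $[gt^*_q,s]$ contain adjacent walls.
\end{thm}

\parit{Proof.}
All pairs of adjacent walls are $U$-translates of $(m_0,m_1)$.
Since $S_3\subset A$, we have $m_1=[t^*_{q_0},\theta']$ for some $q_0\in Q^*$ and some root $\theta'\perp\theta$.
Apply $gc$ to this pair, with $g\in\Pi_1$ and $c\in C$.
For the converse, use that $C$ is transitive on ordered pairs of orthogonal roots.
\qeds

\section{Killing by central symmetries}\label{sec:central}

In this section we prove Theorem~\ref{thm:central}.
Recall that the right-angled Coxeter group of a graph has one generating involution for each vertex, and two generators commute if their vertices are joined.

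\begin{thm}{Proposition}\label{prop}
Let $R$ be the right-angled Coxeter group of a finite graph.
Then there is an orientation preserving subgroup $\Gamma^+$ of finite index in $\Gamma_{\!13}$ and an epimorphism $\Gamma^+\to R$ such that
\begin{enumerate}
\item the kernel is generated by central symmetries, and some product of an odd number of central symmetries in the kernel is trivial;
\item each generator of $R$, and each product of two distinct commuting generators, is the image of a central symmetry.
\end{enumerate}
\end{thm}

\parit{Proof of Theorem~\ref{thm:central} modulo the proposition.}
Take a finite connected simplicial $2$-complex with fundamental group $G$.
Bisect its edges and divide each triangle into three squares; denote the obtained square complex by $T$.

Form a graph with one vertex for each edge of $T$ and one for each midline of a square.
Join the two midlines of every square, and join every midline to the two edges on which it ends.
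Let $R$ be the right-angled Coxeter group of this graph.
The graph has no triangles.
So any nontrivial element of $\Tor R$ is conjugate to a generator or to a product of two commuting generators.

The group $R$ acts transitively on the vertices of $T$ as follows.
An edge swaps its own ends.
A midline swaps the ends of each of its two edges.
All other vertices stay fixed.

Let $H$ be the stabilizer of a vertex.
It is the fundamental group of a cover of the presentation complex of $R$, and this cover has the same vertices as $T$.
To kill $\Tor H$ means to fill all one-edge loops of the cover and all bigons formed by commuting generators.
After that, every edge of the cover is either trivial or homotopic to an edge of $T$, and the only remaining relations are given by the squares of $T$.
Hence $H/\<\Tor H\>\cong\pi_1T=G$.

Let $\Gamma\subset\Gamma^+$ be the preimage of $H$.
By the proposition, $\<\Cen\Gamma\>$ is the whole preimage of $\<\Tor H\>$.
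The theorem follows.
\qeds

\parit{Proof of Proposition~\ref{prop}.}
Denote the generators of $R$ by $s_1,\dots,s_k$, and let $s_0$ be an additional central involution.
In step 1 we choose a subgroup of $U$.
In step 2 we label the walls by $s_0,\dots,s_k$ so that the labels are invariant under this subgroup.
In step 3 we find the kernel of the resulting homomorphism.

\parit{Step 1.}
Fix a minimal vector $\varpi\in Q^*$.
Define $\chi\colon Q^*\to\ZZ_2$ by $\chi(q)=3\,q\cdot\varpi \bmod 2$.
The roots with $\chi=0$ are those orthogonal to $\varpi$.
They form a system $D_5=\{\pm e_a\pm e_b\}$.
The colors of the three mutually orthogonal roots
\[r_1=e_1+e_2,\qquad r_2=e_1-e_2,\qquad r_3=e_3+e_4\]
will be called \emph{special}.
These roots span a primitive sublattice $L\subset Q$.
Since $27>8$, we can choose $\lambda\in Q$ of square $4$ such that $\lambda\notin L+2Q$.

Fix an even $n>k$.
Set $\Omega=Q/nQ$, and $\bar z=\lambda-z$ for $z\in\Omega$.
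Note that $\bar z\ne z$; the pairs $\{z,\bar z\}$ will be called \emph{nodes}.
Define a right action of $\Pi_1$ on $\Omega$ by
\[z\cdot t_q=z+q,\qquad z\cdot\iota=\bar z,\qquad
z\cdot t^*_q=\begin{cases}z&\text{if }\chi(q)=0,\\ \bar z&\text{if }\chi(q)=1.\end{cases}\]
Let $\Lambda\subset\Pi_1$ be the stabilizer of $0$, and let $\tilde\Lambda\subset U$ be its preimage.
It has finite index in $U$.

\begin{thm}{Claim}\label{clm:lambda}
The group $\tilde\Lambda$ is generated by $K$ and central symmetries.
\end{thm}

\parit{Proof.}
The factor $Q\rtimes\<\iota\>$ of $\Pi_1$ has one orbit in $\Omega$.
The orbits of $Q^*\rtimes\<\iota\>$ and the orbits of $\<\iota\>$ are both the nodes.
So $\Lambda$ is the fundamental group of a graph of groups whose graph is a star; see \cite{serre}.
Therefore $\Lambda$ is generated by its vertex groups, which are conjugates of point stabilizers in the two factors.
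It suffices to generate these stabilizers by elements from Lemma~\ref{lem:lift}.

The stabilizer of $0$ in $Q\rtimes\<\iota\>$ is generated by the elements $t_q\iota$ with $q\in\lambda+nQ$.
The lemma applies to them since $n$ is even.

The stabilizer of a point in $Q^*\rtimes\<\iota\>$ consists of $t^*_q$ with $\chi(q)=0$ and $t^*_q\iota$ with $\chi(q)=1$.
Consider the $16$ minimal vectors $q$ with $q\cdot\varpi=\tfrac13$.
They have $\chi=1$, and they form an orbit of $W(D_5)$ whose differences include the roots of $D_5$.
These roots and $2Q^*$ generate $\ker\chi$.
Hence the stabilizer is generated by the elements $t^*_q\iota$ with $q$ congruent modulo $2Q^*$ to one of the $16$ vectors.
\qeds

\parit{Step 2.}
An orbit of $\tilde\Lambda$ on the walls will be called a \emph{class}.
Since $\Lambda\backslash\Pi_1=\Omega$, a class can be written as $[z,r]$ with $z\in\Omega$.
In this case we say that it \emph{visits} the node of $z$.
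From (\ref{eq:walls}) and Lemma~\ref{lem:adjacent} we get the following.
\begin{enumerate}
\item[(a)] The class $[z,r]$ also visits the node of $z+r$.
\item[(b)] If $\chi(r)=0$, then each node $\{z,\bar z\}$ is visited by exactly one class of color $\pm r$.
This class visits precisely the nodes of the points on the line $z+\ZZ r$.
\item[(c)] Adjacent classes visit a common node.
Conversely, suppose that a class of color $\pm r$ visits a node, and $s\perp r$.
Then it is adjacent to a class of color $\pm s$ which visits the same node.
\end{enumerate}

Consider the cube $L/nL=(\ZZ_n)^3\subset\Omega$, with coordinates along $r_1,r_2,r_3$.
By the choice of $\lambda$, distinct points of the cube belong to distinct nodes.
By (b), each line of the cube parallel to an axis determines its own class, which has a special color.
By (b) and (c), two such classes are adjacent if and only if their lines cross.

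Give the label $s_i$ to the classes of the following lines:
\[(*,i,0),\qquad (i,*,1),\qquad (i,i,*),\qquad\text{and}\quad (j,i,*)\ \text{for each edge $ij$ with $i<j$}.\]
Give the label $s_0$ to all remaining classes.
For each $i\ge1$, the classes labeled $s_i$ form a connected set with respect to adjacency.
For distinct $i,j\ge1$, the labels $s_i$ and $s_j$ appear on adjacent classes if and only if $ij$ is an edge.

Let us show that the classes labeled $s_0$ also form a connected set, and that every class is adjacent to one of them.
Call a color \emph{ordinary} if it is a nonspecial color of $D_5$.
The $17$ ordinary colors are connected with respect to orthogonality, since the Petersen graph stays connected after removing a vertex.
Any color is orthogonal to at least $7$ colors of $D_5$, and so to an ordinary one.
By (b) and (c), the classes of ordinary colors which visit a given node form a connected set, and any class visiting this node is adjacent to one of them.
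Finally, the nonspecial roots generate $Q$.
So by (a) one can travel between any two nodes along classes of nonspecial colors.

Set $\Gamma'=M\rtimes\tilde\Lambda$; it has finite index in $\Gamma_{\!13}$.
Define
\[\psi\colon\Gamma'\to R\times\<s_0\>\]
by sending $\tilde\Lambda$ to $1$ and the reflection in each wall to its label.
Adjacent walls have commuting labels.
Of two walls meeting at angle $\pi/4$, at most one has a special color, so one of them is labeled $s_0$.
Hence $\psi$ is a well defined epimorphism.

\parit{Step 3.}
Let $N$ be the subgroup generated by the central symmetries in $\ker\psi$.
Let $N_2\subset N$ consist of the products of an even number of them.
Both are normal in $\Gamma'$.
Note that $\tau_1$ and $\tau_2$ lie in $M\rtimes K$, which is normal in $\Gamma_{\!13}$ and is contained in $\Gamma'$.
For $g\in U$,
\begin{equation}\label{eq:tau}
\psi(g\tau_1g^{-1})\ \text{is the product of the labels of $gm_0$ and $gm_2$}.
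\end{equation}

\begin{thm}{Claim}\label{clm:K}
$K\subset N_2$.
\end{thm}

\parit{Proof.}
Call $g\in U$ \emph{plain} if none of the walls $gm_0,gm_1,gm_2$ has a special color.
For plain $g$, both $g\tau_1g^{-1}$ and $g\tau_2g^{-1}$ lie in $\ker\psi$.
So $N_2$ contains the $g$-conjugate of
\[\tau_2\tau_1=(x_0m_0)^4\,m_1\,m_0\cdot\varepsilon_3\varepsilon_4 .\]
The factor before the dot commutes with $x_2$.
Therefore, if $g$ and $gx_2$ are plain, then
\begin{equation}\label{eq:commute}
g\,\varepsilon_3\varepsilon_4\,g^{-1}\equiv g\,x_2\,\varepsilon_3\varepsilon_4\,x_2\,g^{-1}\pmod{N_2}.
\end{equation}

The elements $x_1$ and $y_1x_1$ commute with $x_2$, and they conjugate $\varepsilon_3\varepsilon_4$ to $\varepsilon_2\varepsilon_4$ and $\varepsilon_1\varepsilon_4$.
Suppose that the four elements
\begin{equation}\label{eq:four}
gx_1,\qquad gx_1x_2,\qquad gy_1x_1,\qquad gy_1x_1x_2
\end{equation}
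are plain.
Apply (\ref{eq:commute}) to $gx_1$ and to $gy_1x_1$, and multiply the results.
We get $g\,ux_2ux_2\,g^{-1}\in N_2$.

The reflections $\varepsilon_1,x_2,\varepsilon_2$ generate $S_4$, where they play the roles of $(12)$, $(23)$, $(34)$.
In this group $ux_2ux_2=(14)(23)=y_2x_2\,u\,x_2y_2$.
Substituting $g=hx_2y_2$, we conclude that $huh^{-1}\in N_2$ provided that the elements (\ref{eq:four}) are plain.

Let us see which colors are involved.
In the rest of this proof the letters $o,x_i,y_i$ also denote the simple roots of $\tilde E_6$, viewed as roots of $E_6$.
The walls attached to the elements (\ref{eq:four}) have five colors.
These are the images under the linear part of $h$ of
\[y_0,\qquad x_1,\quad x_1+y_1,\quad x_2,\quad x_2+y_2 .\]

We may replace $h$ by $hh'$ for any $h'\in\<o,x_0,w_0\>\cong S_4$, since $h'$ commutes with $u$.
The linear part of $h'$ adds the same vector $\delta$ to each of the last four roots.
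This vector depends only on the coset $h'\<x_0,w_0\>$, and the four cosets give
\[\delta=0,\qquad o,\qquad o+x_0,\qquad o+x_0+y_0 .\]
The resulting $16$ colors are distinct.
Only three colors are special, so for one of the cosets the last four colors are all nonspecial.

As $h'$ runs over this coset, the first color runs over the three colors of a system $A_2$.
At most one of them is special.
So $h'$ can be chosen to make all five colors nonspecial, and $huh^{-1}\in N_2$ for every $h\in U$.
\qeds

By Claims~\ref{clm:lambda} and~\ref{clm:K}, we have $\tilde\Lambda\subset N$.
Hence $\Gamma'/N$ is generated by the reflections in the walls, and walls of one class give the same element.
By (\ref{eq:tau}), adjacent walls with equal labels also give the same element.
By step 2, there remains one generator for each label, and these generators satisfy the defining relations of $R\times\<s_0\>$.
Thus $N=\ker\psi$.

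Take a plain $g$ and conjugate $\tau_1$ by suitable elements of $gS_3$.
We get three central symmetries in $N$.
Modulo $N_2$ they equal the $g$-conjugates of $m_0m_1$, $m_1m_2$ and $m_2m_0$, so their product lies in $N_2$.
This is a relation of odd length.

Finally, let $\Gamma^+$ be the orientation preserving subgroup of $\Gamma'$.
It contains $N$, and $\psi(\Gamma^+)$ consists of the words of even length in $s_0,\dots,s_k$.
This group projects isomorphically onto $R$, which gives the required epimorphism.
Its second property follows from (\ref{eq:tau}) and step 2.
\qeds

\section{Moving the centers apart}\label{sec:sparse}

\parit{Proof of Theorem~\ref{thm:sparse}.}
Take $\Gamma$ provided by Theorem~\ref{thm:central}, and fix $\tau_0\in\Cen\Gamma$.

\parit{Step 1: an irreducible lattice.}
The thirteen vectors of Section~\ref{sec:polytope} span a free $\ZZ[\sqrt2]$-module of rank $7$.
The table of products shows that it is invariant under $\Gamma_{\!13}$.
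Let $f$ be the quadratic form on it.
The Galois conjugate of $f$ is positive definite.

Let $\mathcal O$ be the ring of integers of $\QQ(\sqrt2,\sqrt3)$.
The form $f$ has signature $(6,1)$ at two real places of this field and is definite at the other two.
Let $\Sigma\subset\SO(f,\mathcal O)$ consist of the elements which preserve each sheet of the hyperboloid at both indefinite places.
Then $\Sigma$ is an irreducible cocompact lattice in $(\Isom^+\HH^6)^2$, see \cite[Chapter 4]{PR}, and $\Gamma\subset\Sigma$.

For a prime number $\ell$, let $\Sigma(\ell)$ be the principal congruence subgroup.
These subgroups are normal in a cocompact lattice, and a nontrivial element lies in only finitely many of them.
So we may choose an odd $\ell$ such that each nontrivial element of $\Sigma(\ell)$ moves every point by more than $2\rho$.

Let $\mathcal S$ be the set of involutions in the coset $\tau_0\Sigma(\ell)$, and set $\Sigma'=\<\mathcal S\>$.
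Every element of $\mathcal S$ has a one-dimensional fixed space, as does its reduction modulo $\ell$.
Hence it is a central symmetry of $\HH^6\times\HH^6$.
Note that $\Tor\Sigma'=\mathcal S\cup\{1\}$.

Margulis' normal subgroup theorem \cite[Chapter IV]{margulis} states that a noncentral normal subgroup of an irreducible lattice of real rank at least $2$ has finite index.
The group $\Sigma'$ is normal in the lattice $\<\tau_0,\Sigma(\ell)\>$.
So $\Sigma'$ is a cocompact lattice.

\parit{Step 2: the fiber product.}
Adjoin to $\QQ(\sqrt2,\sqrt3)$ the square roots of the spinor norms of finitely many generators of $\Gamma$ and of $\Sigma'$.
Let $p$ be a large prime number which splits completely in the obtained field.
Reduction modulo a prime of $\mathcal O$ over $p$ sends both $\Gamma$ and $\Sigma'$ to the finite simple group $F=\Omega_7(p)$.
By strong approximation for spin groups \cite[Theorem 7.12]{PR}, both homomorphisms are onto for large $p$.
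As above, we may assume that each nontrivial element in the kernel of $\Gamma\to F$ moves every point of $\HH^6$ by more than $2\rho$.
Set
\[\Delta=\{\,(\gamma,\gamma')\in\Gamma\times\Sigma' : \gamma\text{ and }\gamma'\text{ have the same image in }F\,\}.\]
It is a cocompact lattice in $(\Isom^+\HH^6)^3$.

Suppose $(\gamma,\gamma')\in\Delta$ is nontrivial and has finite order.
The kernel of $\Gamma\to F$ is torsion free, so $\gamma'\in\mathcal S$ and $\gamma^2=1$.
The fixed space of $\gamma$ is one-dimensional, since this is true modulo $p$.
Hence $\gamma\in\Cen\Gamma$, which proves property 2.

Consider the product of two distinct central symmetries in $\Delta$.
Its second component lies in $\Sigma(\ell)$.
If that component is trivial, then the first one is a nontrivial element in the kernel of $\Gamma\to F$.
In both cases the product moves every point by more than $2\rho$, which proves property 3.

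Let $x\in\HH^6$ and $x'\in\HH^6\times\HH^6$ be the centers of $\tau_0$.
Let $F_0\subset F$ be the centralizer of the image of $\tau_0$.
If $\gamma\in\Gamma$ maps to $F_0$, then $(\gamma x,x')$ is the center of $(\gamma\tau_0\gamma^{-1},\tau_0)\in\Delta$.
These points form at least $|F_0|/(2|\Gamma_x|)$ orbits, where $\Gamma_x$ is the stabilizer of $x$.
This proves property 4 for large $p$.

\parit{Step 3: the fundamental group.}
By \cite{armstrong}, we need to show that $\Delta/\<\Tor\Delta\>\cong G$.

The involutions in $F$ with one-dimensional fixed space form a single conjugacy class $\mathcal C$.
Indeed, the spinor norm determines the value of $f$ on the fixed line up to squares, and $F$ is transitive on such lines.
Hence both $\Cen\Gamma$ and $\mathcal S$ map onto $\mathcal C$.

Let $\Sigma''$ be generated by the products $\tau'\tau''$, where $\tau',\tau''\in\mathcal S$ have the same image in $F$.
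It is a normal subgroup of $\Sigma'$.
Choosing $\tau\in\Cen\Gamma$ with the same image, we get $(1,\tau'\tau'')=(\tau,\tau')(\tau,\tau'')$.
Thus $1\times\Sigma''\subset\<\Tor\Delta\>$.

The group $F'=\Sigma'/\Sigma''$ is generated by the image $\mathcal C'$ of $\mathcal S$.
The projection $\mathcal C'\to\mathcal C$ is a bijection which respects conjugation.
It follows that $F'$ is a central extension of $F$, that $\mathcal C'$ is one conjugacy class, and that commuting elements of $\mathcal C$ have commuting lifts.

The commutator subgroup of $F'$ is a perfect central extension of $F$.
For $p\ge5$ the universal central extension of $F$ is the double cover $\mathrm{Spin}_7(p)$; see \cite{steinberg}.
Two elements of $\mathcal C$ with orthogonal fixed lines commute, but their lifts to $\mathrm{Spin}_7(p)$ anticommute.
So the commutator subgroup of $F'$ is $F$ itself.
Therefore $F'=F\times\<\zeta\>$, where $\zeta^2=1$ and all elements of $\mathcal C'$ have second component $\zeta$.

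We conclude that $\Delta/(1\times\Sigma'')=\Gamma\times\<\zeta\>$, and that the central symmetries of $\Delta$ map onto the set of pairs $(\tau,\zeta)$ with $\tau\in\Cen\Gamma$.
By the relation of odd length in Theorem~\ref{thm:central}, the subgroup generated by these pairs contains $(1,\zeta)$.
Hence
\[\Delta/\<\Tor\Delta\>\cong\Gamma/\<\Cen\Gamma\>\cong G .\]
\qeds

\section{The Fano resolution}\label{sec:fano}

The twistor space $Z=\SO_0(6,1)/\mathrm U(3)$ consists of the pairs $(x,J)$, where $x\in\HH^6$ and $J$ is a positively oriented orthogonal complex structure on $T_x\HH^6$.
It is a $\CP^3$-bundle over $\HH^6$.
It is also a coadjoint orbit, so it carries an invariant symplectic form.
The following fact is taken from \cite{reznikov,FP}.

\begin{thm}{Lemma}\label{lem:twistor}
The space $Z$ has an invariant symplectic form $\omega$ and a compatible invariant almost complex structure, such that $\omega$ is the Chern form of an invariant connection on the anticanonical bundle.
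\end{thm}

We recall the reason.
The space $Z$ is the orbit of the weight $\nu=e_1+e_2+e_3$.
The roots positive on $\nu$ are the compact roots $e_a+e_b$ and the noncompact roots $e_a$.
The Killing form has opposite signs on the two kinds, so the compatible structure has weights $e_a+e_b$ and $-e_a$.
Their sum is $2\nu-\nu=\nu$.
Hence the anticanonical bundle is the prequantum bundle of the orbit.

\begin{thm}{Lemma}\label{lem:circle}
For any $x\in\HH^6$ there is a Hamiltonian circle action on $Z$ which fixes the fiber over $x$ and is free elsewhere.
Its half-turn is the central symmetry at $x$.
Its moment map is a positive multiple of $\cosh r-1$, where $r$ is the distance to $x$ in $\HH^6$.
\end{thm}

\parit{Proof.}
Using the exponential map and radial parallel transport, identify $Z$ with the set of pairs $(J,v)$, where $J$ is in the fiber over $x$ and $v\in T_x\HH^6$.
Let the circle act by $(J,v)\mapsto(J,e^{\varphi J}v)$, and denote the generating vector field by $X$.
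Only the statement about the moment map needs a proof.

The $1$-form $\omega(X,\cdot)$ is $\SO(6)$-invariant.
At a point with $v\ne0$ the stabilizer is $\mathrm U(2)$.
Its fixed tangent vectors are spanned by $X$ and $\partial_r$.
Since the form vanishes on $X$, it equals $h(r)\,dr$ for some function $h$.

The surface $\{(J,av+bJv):a,b\in\RR\}$ is an orbit of $\SO_0(2,1)$ and projects onto a hyperbolic plane.
On it, $\omega$ is a nonzero constant multiple of the area form.
So $h(r)$ is a nonzero multiple of $\sinh r$.
It remains to reverse the circle if necessary.
\qeds

\parit{Proof of Theorem~\ref{thm:fano}.}
Equip $Z^3$ with the product form, also denoted by $\omega$.
This is a simply connected manifold of dimension $36$.

\parit{The model.}
Let $\tau$ be a central symmetry of $(\HH^6)^3$.
Its fixed set in $Z^3$ is the fiber $\Phi=(\CP^3)^3$ over the center, which has complex codimension $9$.
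Take the diagonal of the three circle actions from Lemma~\ref{lem:circle}.
Its moment map $\mu\colon Z^3\to[0,\infty)$ is proper.
It has a nondegenerate minimum along $\Phi$ and no other critical points.

For $s>0$ apply the symplectic cut \cite{lerman} to $Z^3/\tau$ at level $s$.
That is, remove $\{\mu<s\}$ and collapse each circle orbit in $\{\mu=s\}$ to a point.
We get a smooth symplectic manifold.
It is the union of $\{\mu>s\}/\tau$, with its original form, and a symplectic submanifold $D$ of codimension $2$ which is a $\CP^8$-bundle over $\Phi$.

Let $\beta\in H_2(D)$ be the class of a line in a fiber.
For small $s$, the normal model of the construction is the resolution of $\CC^9/\pm1$ by the line bundle of degree $-2$ over $\CP^8$.
Chern classes do not change when $s$ varies.
So for all $s$
\[D\cdot\beta=-2\qquad\text{and}\qquad c_1(\beta)=9-2=7 .\]
By the Duistermaat--Heckman theorem \cite{DH}, the area $\omega(\beta)$ is an affine function of $s$.
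It is positive and tends to $0$ as $s\to0$, so it is a positive multiple of $s$.
Fix $s$ such that $\omega(\beta)=7$.

Choose $\rho$ so large that $\{\mu\le s+1\}$ lies over the ball of radius $\rho/2$ around the center of $\tau$.
By homogeneity, neither $s$ nor this condition on $\rho$ depends on $\tau$.

\parit{The manifold.}
Take $\Delta$ provided by Theorem~\ref{thm:sparse} for $G$ and $\rho$.
It acts on $Z^3$ properly and cocompactly, and freely away from the fibers over the centers.
So $Z^3/\Delta$ is a closed symplectic orbifold whose singular set consists of finitely many copies of $\Phi$.
These copies have disjoint neighborhoods isomorphic to $\{\mu<s+1\}/\tau$.
Perform the cut in each of them.
We get a closed symplectic manifold $(Y,\omega)$ with disjoint submanifolds $D_1,\dots,D_d$ and classes $\beta_1,\dots,\beta_d$, where $d>\rho$.

By Lemma~\ref{lem:twistor}, the class $c_1(Y)-[\omega]$ restricts to zero on $Y\setminus\bigcup D_j$.
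By the exact sequence of the pair and the Thom isomorphism, it is Poincar\'e dual to $\sum a_j[D_j]$ for some real numbers $a_j$.
Evaluating on $\beta_j$, we get $-2a_j=7-7=0$.
Hence $c_1(Y)=[\omega]$.

The elements of $\Delta$ with fixed points in $Z^3$ are exactly those of finite order.
So by \cite{armstrong}, $\pi_1(Z^3/\Delta)=\Delta/\<\Tor\Delta\>\cong G$.
Each cut replaces a neighborhood which retracts to $\Phi$ by one which retracts to $D_j$, keeping the same connected boundary.
Both $\Phi$ and $D_j$ are simply connected.
By van Kampen's theorem, $\pi_1Y\cong G$.

Finally, $D_i\cdot\beta_j=-2\delta_{ij}$, so $b_2(Y)\ge d>\rho$, and $\rho$ can be taken arbitrarily large.
\qeds

Corollary~\ref{cor} follows from the theorem for trivial $G$ and the boundedness of complex Fano manifolds \cite{KMM}.

\section{Comments}

\parbf{Lower dimensions.}
For the trivial group the first factor is not needed.
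The lattice $\Sigma'$ of Section~\ref{sec:sparse} is generated by central symmetries of $\HH^6\times\HH^6$ with distant centers, and it has no other torsion.
The argument of Section~\ref{sec:fano} applies to $Z^2/\Sigma'$, with $c_1(\beta)=6-2=4$.
As $\rho\to\infty$, the resulting manifolds contain larger and larger parts of the model, so their volumes tend to infinity.
This proves the following.

\begin{thm}{Theorem}
There are simply connected symplectic Fano manifolds of dimension $24$ with arbitrarily large Chern number $c_1^{12}$.
\end{thm}

We have no reason to think that $24$ or $36$ is optimal.
Twistor spaces of $\HH^{2n}$ are Fano only for $n\ge3$, so the method says nothing below dimension $12$.

\parbf{Hyperbolic spaces of large dimension.}
It is asked in \cite{PP} whether $\HH^m$ has a simply connected compact quotient for large $m$.
We do not answer this question.
Theorem~\ref{thm:central} depends on a particular polytope in $\HH^6$, and the collapse of the fundamental group in Section~\ref{sec:sparse} depends on real rank $2$.

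\end{document}
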